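\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{case}{Case}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\BB{\mathbb{B}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[A sharp monotonicity formula for two elliptic operators]{A sharp Alt--Caffarelli--Friedman formula for two different elliptic operators and optimal H\"older regularity in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}


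\begin{abstract}
We determine how small the Alt--Caffarelli--Friedman exponent can be when the two phases are governed by different elliptic operators with constant coefficients. In dimension three, the infimum of the exponent over all pairs of operators is exactly one, and we give an explicit monotonicity formula with that exponent. In higher dimensions the infimum is zero, and we identify the single ratio of eigenvalues which controls the degeneration. As a consequence, three-dimensional two-phase configurations with comparable fluxes are $C^{0,1/2}$, whatever the anisotropy, and the exponent $1/2$ is optimal. We also obtain $C^{2,1/2}$ regularity for the Bellman equation with two operators in dimension three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:Introduction}
Two non-negative subharmonic functions with disjoint positivity sets cannot both decay slowly at a point. By the monotonicity formula of H. W. Alt, L. A. Caffarelli, and A. Friedman \cite{ACF}, the product of their suprema over a ball of radius $r$ is $O(r^2)$. This fact underlies the Lipschitz regularity of solutions to many two-phase problems. When the two functions are subsolutions for \emph{different} operators, the exponent can be smaller than $2$, and Lipschitz regularity can fail in dimension three \cite{CDS, ST}. N. Soave and S. Terracini \cite{ST} proved a monotonicity formula in this setting, with a positive exponent that depends on the operators through an optimal partition problem. This leaves the problem of finding how small the exponent can be, and in particular whether any regularity survives when the anisotropy is large. We solve that problem in every dimension $N\geq 3$.

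Let $A_1$ and $A_2$ be symmetric, positive definite $N\times N$ matrices, where $N\geq 3$, and set
\[
L_iu:=\tr(A_iD^2u),\qquad |x|_i:=\langle A_i^{-1}x,x\rangle^{1/2},\qquad E_i(r):=\{x\in\RR^N:|x|_i<r\}.
\]
Let $\lambda_1\leq\cdots\leq\lambda_N$ be the eigenvalues of $A_1^{-1}A_2$. The quantity that governs our results is the ratio that remains once the two extreme eigenvalues are discarded,
\begin{equation}
\label{eq:Lambda}
\Lambda:=\lambda_{N-1}/\lambda_2\geq 1.
\end{equation}
Observe that \emph{$\Lambda=1$ for every pair of operators when $N=3$}. Multiplying $A_2$ by a positive constant does not change the subsolutions of $L_2$, so we assume throughout that
\begin{equation}
\label{eq:Normalization}
\lambda_2=1.
\end{equation}

\begin{defn}[Admissible pairs and the optimal exponent]
\label{defn:Admissible}
A pair $(u_1,u_2)$ is \emph{admissible} on open sets $(\Omega_1,\Omega_2)$ if each $u_i$ is a bounded, continuous, non-negative function on $\Omega_i$ with $L_iu_i\geq 0$ in the sense of distributions, and $u_1u_2=0$ on $\Omega_1\cap\Omega_2$. We name only one set when $\Omega_1=\Omega_2$. We let $\nu(A_1,A_2)$ be the supremum of those $\nu\geq 0$ for which there is a constant, $K$, such that
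\[
\sup_{B_r}u_1\,\sup_{B_r}u_2\leq Kr^\nu\sup_{B_1}u_1\,\sup_{B_1}u_2,\qquad 0<r\leq 1,
\]
for all pairs which are admissible on $B_1$.
\end{defn}

\subsection{Summary of main results}
\label{subsec:Summary}
We begin with an estimate in which neither the exponent nor the constant depends on the ellipticity of the operators.

\begin{thm}[Product estimate]
\label{thm:Product}
There is a constant, $K=K(N)$, with the following property. Assume that $\Lambda=1$, which is always the case when $N=3$. If $(u_1,u_2)$ is admissible on $(E_1(1),E_2(1))$, then
\begin{equation}
\label{eq:Product}
\sup_{E_1(r)}u_1\,\sup_{E_2(r)}u_2\leq Kr\sup_{E_1(1)}u_1\,\sup_{E_2(1)}u_2,\qquad 0<r\leq 1.
\end{equation}
\end{thm}

There is an exact monotonicity formula with the same exponent. For $0<\varrho<r$, define
\begin{equation}
\label{eq:Kernel}
k_r(\varrho):=2\int_0^{\sqrt{r^2-\varrho^2}}(\varrho^2+\sigma^2)^{(1-N)/2}\,d\sigma.
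\end{equation}
When $\varrho\leq r/2$, this kernel is comparable to the classical weight, $\varrho^{2-N}$. When $N=3$, it is equal to $2\varrho^{-1}\arccos(\varrho/r)$.

\begin{thm}[Monotonicity formula]
\label{thm:Monotonicity}
Under the hypotheses of Theorem \ref{thm:Product}, the function
\begin{equation}
\label{eq:Phi}
\Phi(r):=\frac{1}{r^2}\prod_{i=1}^2\int_{E_i(r)}\langle A_iDu_i,Du_i\rangle\,k_r(|x|_i)\,dx
\end{equation}
is finite and non-decreasing on $(0,1)$.
\end{thm}

Our next result shows that the exponent cannot be improved and that the hypothesis on $\Lambda$ cannot be dropped.

\begin{thm}[Size of the optimal exponent]
\label{thm:Exponent}
For each $N\geq 3$, the infimum of $\nu(A_1,A_2)$ over all pairs with $\Lambda=1$ is equal to $1$. If $\Lambda>1$, then
\begin{equation}
\label{eq:TwoSided}
c\,\Lambda^{-N/2}\leq\nu(A_1,A_2)\leq\frac{16}{\log\Lambda},
\end{equation}
for a positive constant, $c=c(N)$. Hence, the exponent is bounded away from zero on a family of pairs if and only if $\Lambda$ is bounded on that family, and
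\[
\inf_{A_1,A_2}\nu(A_1,A_2)=
\begin{cases}
1&\hbox{if }N=3,\\
0&\hbox{if }N\geq 4.
\end{cases}
\]
\end{thm}

In a two-phase problem, the free boundary condition ties the flux of one phase to that of the other. If the fluxes are comparable, the exponent is shared equally between the phases.

\begin{thm}[Optimal H\"older regularity of two-phase configurations]
\label{thm:Holder}
Assume that $\Lambda=1$. Let $(u_1,u_2)$ be admissible on $B_1$, with $L_iu_i=0$ on $\{u_i>0\}$, and suppose that the measures $\mu_i:=L_iu_i$ obey
\begin{equation}
\label{eq:Flux}
\kappa^{-1}\mu_2\leq\mu_1\leq\kappa\mu_2,
\end{equation}
for some constant $\kappa\geq 1$. Then there is a constant, $C=C(A_1,A_2,\kappa)$, such that
\[
\|u_1\|_{C^{0,1/2}(\bar B_{1/2})}+\|u_2\|_{C^{0,1/2}(\bar B_{1/2})}\leq C\Big(\sup_{B_1}u_1+\sup_{B_1}u_2\Big).
\]
For every $N\geq 3$ and $\alpha>1/2$, there are matrices and functions which satisfy these hypotheses and for which neither $u_1$ nor $u_2$ belongs to $C^{0,\alpha}(\bar B_{1/2})$.
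\end{thm}

\begin{cor}[Conductivity jumps and Bellman equations]
\label{cor:Bellman}
Let $A_1$ and $A_2$ be any two symmetric, positive definite $3\times 3$ matrices, not necessarily obeying \eqref{eq:Normalization}.
\begin{enumerate}
\item Let $A(u):=A_1$ if $u>0$ and $A(u):=A_2$ if $u\leq 0$. Every weak solution, $u\in H^1(B_1)$, to $\Div(A(u)Du)=0$ belongs to $C^{0,1/2}_{\mathrm{loc}}(B_1)$.
\item Every viscosity solution, $v\in C(B_1)$, to $\min\{L_1v,L_2v\}=0$ belongs to $C^{2,1/2}_{\mathrm{loc}}(B_1)$.
\end{enumerate}
The same conclusions hold when $N\geq 4$ and $\Lambda=1$.
\end{cor}

\subsection{Connections with previous research}
\label{subsec:Survey}
When $A_1=A_2$, one has $\nu=2$. The proof in \cite{ACF} rests on the inequality of S. Friedland and W. K. Hayman \cite{FH} for the characteristic exponents of disjoint cones; see also \cite{CaffarelliSalsa}. That inequality is proved by symmetrization, and two different operators have no common symmetrization.

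The closest earlier work is that of Soave and Terracini \cite{ST}. They obtained an anisotropic monotonicity formula with an exponent in $(0,2]$, showed that this exponent can be less than $2$, and applied the formula to Liouville theorems and to segregation problems. Their exponent is defined by a spectral problem on the sphere which involves the coefficients. The functional \eqref{eq:Phi} differs from theirs in that each phase is integrated over its own ellipsoid, against the kernel \eqref{eq:Kernel}. As far as we know, no lower bound independent of ellipticity was previously available when $N\geq 3$.

L. A. Caffarelli, D. De Silva, and O. Savin \cite{CDS} studied two-phase free boundary problems for two different operators. They proved Lipschitz regularity in the plane, deduced $C^{2,1}$ regularity for the planar Bellman equation with two operators, and observed that the Lipschitz estimate does not extend to dimension three for general free boundary conditions. Theorem \ref{thm:Holder} gives the exact extent of this failure. The Bellman equation with two operators was treated earlier by H. Brezis and L. C. Evans \cite{BrezisEvans}, and the equation with a conductivity jump by J. Andersson and H. Mikayelyan \cite{AnderssonMikayelyan}. The theorems of De Giorgi and of Evans and Krylov apply to the equations in Corollary \ref{cor:Bellman}, but they give exponents which depend on the ellipticity.

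Our proof uses subharmonic functions whose \emph{traces on a hyperplane} have disjoint positivity sets. Such pairs were considered by S. Terracini, G. Verzini, and A. Zilio \cite{TVZ}, who proved a monotonicity formula for them with an implicitly defined exponent. We need the sharp value of that exponent only as a tool, and we include a complete proof. The argument compares a function at two points by means of the maximum principle. This method goes back to A. Brandt \cite{Brandt} and to H. Ishii and P.-L. Lions \cite{IshiiLions}, and has a probabilistic counterpart in the couplings of T. Lindvall and L. C. G. Rogers \cite{LindvallRogers}.

\subsection{Extensions and open questions}
\label{subsec:Extensions}
We determine the worst exponent over all pairs of operators, but not the value of $\nu(A_1,A_2)$ for each individual pair. The bounds in \eqref{eq:TwoSided} do not match. In the examples which prove that Theorem \ref{thm:Holder} is sharp, the fluxes are comparable but need not be equal. We therefore make no claim that the exponent $1/2$ is optimal for the two particular equations in Corollary \ref{cor:Bellman}.

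\subsection{Outline of the article}
\label{subsec:Guide}
When $\Lambda=1$, each of the two matrices is a rank-one perturbation of one common matrix. In Section \ref{sec:Preliminaries}, we absorb these perturbations into an additional variable. Both operators then become the Laplacian on $\RR^{N+1}$, at the price that the phases are disjoint only on a hyperplane. In Section \ref{sec:TwoPoint}, we prove a two-point estimate for such functions and deduce Theorem \ref{thm:Product}. Section \ref{sec:Monotonicity} contains the proof of Theorem \ref{thm:Monotonicity}. In Section \ref{sec:Optimality}, we construct the extremal examples and prove Theorem \ref{thm:Exponent}. We prove Theorem \ref{thm:Holder} and Corollary \ref{cor:Bellman} in Section \ref{sec:Regularity}.

\subsection{Notation and conventions}
\label{subsec:Notation}
We write $B_r(x_0)$ for an open ball in $\RR^N$ and $B_r:=B_r(0)$. The corresponding ball about the origin in $\RR^{N+1}$ is $\BB_r$. Points of $\RR^{N+1}=\RR^N\times\RR$ are written $X=(x,s)$ and $Y=(y,t)$, and $Y^*:=(y,-t)$. The letters $C$ and $c$ stand for positive constants whose values may change between occurrences.

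\section{Preliminaries}
\label{sec:Preliminaries}
We first recall how subharmonic functions are built from spherical domains, and then describe the passage to $\RR^{N+1}$.

A continuous, non-negative function which is harmonic on its positivity set is subharmonic. Let $\omega$ be an open subset of the unit sphere in $\RR^d$ with smooth, possibly empty, boundary. Let $\varphi\geq 0$ be a first Dirichlet eigenfunction of $\omega$, extended by zero, and write its eigenvalue as $\gamma(\gamma+d-2)$ with $\gamma\geq 0$. Then
\begin{equation}
\label{eq:Homogeneous}
W(X):=|X|^\gamma\varphi(X/|X|)
\end{equation}
is continuous, non-negative, and subharmonic on $\RR^d$. We call $\gamma$ the \emph{characteristic exponent} of $\omega$.

The exponent $\nu(A_1,A_2)$ is unaffected by a linear change of variables. One may also replace the balls in Definition \ref{defn:Admissible} by the ellipsoids $E_i(r)$, since only the constant $K$ changes. If an admissible pair consists of non-zero homogeneous functions of degrees $\gamma_1$ and $\gamma_2$, then
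\begin{equation}
\label{eq:UpperBound}
\nu(A_1,A_2)\leq\gamma_1+\gamma_2.
\end{equation}

\begin{lem}[Lifting to one more dimension]
\label{lem:Lifting}
There are linear maps, $T_1,T_2:\RR^{N+1}\to\RR^N$, and a diagonal matrix, $M$, with diagonal entries in $[1,\sqrt\Lambda]$, such that
\begin{equation}
\label{eq:T}
T_iT_i^{\top}=A_i\qquad\hbox{and}\qquad T_1(Mx,0)=T_2(x,0),\quad\forall\,x\in\RR^N.
\end{equation}
The map $T_i$ takes $\BB_r$ onto $E_i(r)$. If $(u_1,u_2)$ is admissible on $(E_1(1),E_2(1))$, then the functions $U_i:=u_i\circ T_i$ are continuous, non-negative, and subharmonic on $\BB_1$, and
\begin{equation}
\label{eq:Traces}
U_1(Mx,0)\,U_2(x,0)=0\qquad\hbox{whenever }|Mx|<1.
\end{equation}
In particular, $M$ is the identity when $\Lambda=1$.
\end{lem}

\begin{proof}
Choose an invertible matrix, $P$, with $A_1=PP^\top$ and $A_2=P\diag(\lambda_1,\ldots,\lambda_N)P^\top$. By \eqref{eq:Lambda} and \eqref{eq:Normalization}, we have $\lambda_1\leq 1=\lambda_2\leq\lambda_{N-1}=\Lambda\leq\lambda_N$. Set
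\begin{align*}
C_1&:=\diag(\lambda_1,1,\ldots,1),& f_1&:=\sqrt{1-\lambda_1}\,e_1,\\
C_2&:=\diag(\lambda_1,\lambda_2,\ldots,\lambda_{N-1},\Lambda),& f_2&:=\sqrt{\lambda_N-\Lambda}\,e_N.
\end{align*}
Then $A_i=P(C_i+f_if_i^\top)P^\top$. The identities \eqref{eq:T} hold for
\[
T_i(x,s):=P(C_i^{1/2}x+sf_i)\qquad\hbox{and}\qquad M:=C_1^{-1/2}C_2^{1/2}.
\]
Because $T_iT_i^\top=A_i$, the restriction of $T_i$ to $(\ker T_i)^\perp$ is an isometry onto $(\RR^N,|\cdot|_i)$, and so $T_i\BB_r=E_i(r)$. For smooth $u$, we have $\Delta(u\circ T_i)=(L_iu)\circ T_i$. Mollification therefore shows that $U_i$ is subharmonic. Finally, \eqref{eq:Traces} follows from \eqref{eq:T}, since $|x|\leq|Mx|$.
\end{proof}

\section{A two-point estimate}
\label{sec:TwoPoint}
In this section, we bound the product $U(X)V(Y)$ of two subharmonic functions with disjoint traces in terms of
\begin{equation}
\label{eq:rho}
\rho(X,Y):=\tfrac12\big(|X-Y|+|X-Y^*|\big).
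\end{equation}
The function $\rho$ is convex on $\RR^{N+1}\times\RR^{N+1}$ and even in each of $s$ and $t$. It vanishes exactly when $X=Y\in\RR^N\times\{0\}$, and it obeys
\begin{equation}
\label{eq:rhoBounds}
\tfrac12|X-Y|\leq\rho(X,Y)\leq|X|+|Y|.
\end{equation}

\subsection{Choice of increments}
The following lemma tells us how to move the two points simultaneously.

\begin{lem}[Second variation of $\rho$]
\label{lem:Coupling}
Suppose that $\rho(X,Y)>0$, and let $(p,q)$ be a subgradient of $\rho$ at $(X,Y)$. There are orthonormal bases, $\{h_k\}$ and $\{h_k'\}$, of $\RR^{N+1}$ for which the functions $\rho_k(\tau):=\rho(X+\tau h_k,Y+\tau h_k')$ are smooth near $\tau=0$, and the vectors $a,b\in\RR^{N+1}$ with entries $a_k:=p\cdot h_k$ and $b_k:=q\cdot h_k'$ obey
\begin{gather}
\label{eq:Coupling}
\rho_k'(0)=a_k+b_k,\qquad \rho(X,Y)\sum_k\rho_k''(0)\leq 2\,a\cdot b,\\
\label{eq:abBounds}
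|a|\leq 1,\qquad|b|\leq 1,\qquad|a|^2+|b|^2\geq\tfrac12.
\end{gather}
\end{lem}

\begin{proof}
By evenness, we may assume that $s,t\geq 0$. Then $|X-Y^*|\geq|X-Y|$, and so $X\neq Y^*$. Once $\rho_k$ is known to be smooth, the identity for $\rho_k'(0)$ follows from the subgradient inequality. Moreover, $|a|=|p|\leq 1$ and $|b|=|q|\leq 1$, because $\rho$ is $1$-Lipschitz in each variable. We check the remaining assertions in two cases.

\begin{case}[$x=y$]
Let $n:=(0,1)\in\RR^N\times\RR$, so that $X-Y^*=(s+t)n$ with $s+t>0$. Then $p=\frac12(n+\xi)$ and $q=\frac12(n-\xi)$, for some vector $\xi$ with $|\xi|\leq 1$. Take $h_k=h_k'$ to be the standard basis. Along each of these increments, $X-Y$ is constant and $X-Y^*$ moves parallel to $n$, so $\rho_k$ is affine near $0$. We have
\[
a\cdot b=\tfrac14(1-|\xi|^2)\geq 0\qquad\hbox{and}\qquad|a|^2+|b|^2=\tfrac12(1+|\xi|^2)\geq\tfrac12.
\]
\end{case}

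\begin{case}[$x\neq y$]
Now $\rho$ is smooth near $(X,Y)$. Let $w:=|x-y|$, and identify the plane spanned by $((x-y)/w,0)$ and $(0,1)$ with $\CC$, so that these vectors correspond to $1$ and $i$. On this plane, the map $Y\mapsto Y^*$ is complex conjugation. Write
\[
X-Y^*=r_+e^{i\theta_+}\qquad\hbox{and}\qquad X-Y=r_-e^{i\theta_-}.
\]
Then $r_\pm\cos\theta_\pm=w>0$, and
\[
p=\tfrac12\big(e^{i\theta_+}+e^{i\theta_-}\big),\qquad q=-\tfrac12\big(e^{-i\theta_+}+e^{i\theta_-}\big).
\]
On the orthogonal complement of the plane, we take $h_k=h_k'$ to be any orthonormal basis. For these indices, $\rho_k$ is constant and $a_k=b_k=0$. In the plane, we take
\[
h=e^{i\theta_+}\zeta\qquad\hbox{and}\qquad h'=-e^{-i\theta_+}\zeta,\qquad\zeta\in\{1,i\}.
\]
The increment of $X-Y^*$ is $h-\overline{h'}=2(\Real\zeta)e^{i\theta_+}$. It is parallel to $X-Y^*$ and contributes nothing to the second derivative. The increment of $X-Y$ is $h-h'=2\zeta\cos\theta_+$. Since the planar Laplacian of $|Z|$ is $1/|Z|$, we find that $\sum_k\rho_k''(0)=2\cos^2\theta_+/r_-$. Using $r_+\cos\theta_+=r_-\cos\theta_-$, we obtain
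\[
\rho\sum_k\rho_k''(0)=\frac{(r_++r_-)\cos^2\theta_+}{r_-}=\cos\theta_+(\cos\theta_++\cos\theta_-).
\]
On the other hand, $a\cdot b$ is the real inner product of
\[
e^{-i\theta_+}p=\tfrac12\big(1+e^{i(\theta_--\theta_+)}\big)\qquad\hbox{and}\qquad-e^{i\theta_+}q=\tfrac12\big(1+e^{i(\theta_-+\theta_+)}\big).
\]
Therefore,
\begin{align*}
2\,a\cdot b&=\tfrac12\big(1+\cos2\theta_++\cos(\theta_--\theta_+)+\cos(\theta_-+\theta_+)\big)\\
&=\cos\theta_+(\cos\theta_++\cos\theta_-),
\end{align*}
and \eqref{eq:Coupling} holds with equality. Lastly, $|a|^2+|b|^2=1+\cos\theta_+\cos\theta_-\geq 1$.
\end{case}
This proves the lemma in both cases.
\end{proof}

\subsection{The estimate for functions with disjoint traces}
We now combine Lemma \ref{lem:Coupling} with the maximum principle.

\begin{prop}[Two-point estimate]
\label{prop:TwoPoint}
There is a constant, $K=K(N)$, with the following property. Let $U,V:\BB_1\to[0,1]$ be continuous and subharmonic, with $U(x,0)V(x,0)=0$ for $|x|<1$. Then
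\[
U(X)V(Y)\leq K\rho(X,Y),\qquad\forall\,X,Y\in\BB_{1/2}.
\]
\end{prop}

\begin{proof}
For $0\leq\rho\leq 2$, set $\omega(\rho):=\rho^{1/2}\exp(-\rho^{1/4})$. For $\rho>0$, we have
\begin{equation}
\label{eq:theta}
\theta:=\frac{\rho\omega'}{\omega}=\frac12-\frac14\rho^{1/4}\qquad\hbox{and}\qquad-\frac{\rho^2\omega''}{\omega}=\theta-\theta^2+\frac{\rho^{1/4}}{16}\geq\theta-\theta^2.
\end{equation}
Thus, $\omega$ is increasing and concave, and $e^{-2}\rho^{1/2}\leq\omega\leq\rho^{1/2}$. Fix $X_0\in\BB_{1/2}$ and let $\chi(X):=200|X-X_0|^2$. We claim that, for a large constant $L=L(N)$,
\begin{equation}
\label{eq:Claim}
F(X,Y):=2\sqrt{U(X)V(Y)}-L\omega(\rho(X,Y))-\chi(X)\leq 0
\end{equation}
on the compact set $\mathcal K:=\{|X-X_0|\leq 1/8,\ |Y|\leq 7/8\}$. Taking $X=X_0$ then proves the proposition with $K=L^2/4$. We suppose that $F$ has a positive maximum on $\mathcal K$ and derive a contradiction.

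\begin{step}[Reduction to smooth functions and location of the maximum]
Mollify $U$ and $V$ and add a small positive constant to each. The new functions are smooth, positive, and subharmonic near $\bar\BB_{7/8}$, and they are uniformly close to the old ones there. The original function $F$ is non-positive on $\{\rho=0\}$. Hence, if the approximation is close enough, the new function $F$ still has a positive maximum, and every maximum point has $\rho>0$. We keep the notation $U$, $V$, $F$ for the new functions and write $G:=2\sqrt{U(X)V(Y)}$. We may assume that $G\leq 3$.

At a maximum point, $(X,Y)$, we have
\begin{equation}
\label{eq:AtMax}
L\omega(\rho)+\chi(X)<G\leq 3.
\end{equation}
It follows that $|X-X_0|<1/8$ and, provided $L\geq 12e^2$, that $\rho\leq 1/16$. By \eqref{eq:rhoBounds}, we then have $|Y|<3/4$. The maximum point is therefore interior to $\mathcal K$.
\end{step}

\begin{step}[First-order conditions]
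Let $\ell:=L\omega'(\rho(X,Y))>0$. Since $\omega$ is concave, the function $G-\chi-\ell\rho$ also has a local maximum at $(X,Y)$. Since $\rho$ is convex, $\ell^{-1}D(G-\chi)$ is a subgradient, $(p,q)$, of $\rho$ at that point. In other words,
\begin{equation}
\label{eq:FirstOrder}
\tfrac12G\,D\log U(X)=\ell p+D\chi(X)\qquad\hbox{and}\qquad\tfrac12G\,D\log V(Y)=\ell q.
\end{equation}
Let $h_k$, $h_k'$, $a$, $b$ be given by Lemma \ref{lem:Coupling}. The vector $g$ with entries $g_k:=D\chi(X)\cdot h_k$ obeys $|g|\leq 50$.
\end{step}

\begin{step}[Second-order condition]
Set $G_k(\tau):=G(X+\tau h_k,Y+\tau h_k')$. Differentiating twice and summing over $k$ gives
\[
\sum_kG_k''(0)=\frac G2\left(\frac{\Delta U}{U}+\frac{\Delta V}{V}\right)-\frac G4\sum_k\big(h_k\cdot D\log U-h_k'\cdot D\log V\big)^2.
\]
By subharmonicity, \eqref{eq:FirstOrder}, and \eqref{eq:AtMax}, we obtain
\[
\sum_kG_k''(0)\geq-\frac{|\ell(a-b)+g|^2}{G}\geq-\frac{|\ell(a-b)+g|^2}{L\omega}.
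\]
The second derivative of $F$ along each of these lines is non-positive. Summing and applying \eqref{eq:Coupling} yields
\[
0\geq-\frac{L(\omega')^2}{\omega}|a-b|^2-L\omega''|a+b|^2-\frac{2L\omega'}{\rho}\,a\cdot b-\mathcal E,
\]
where
\[
\mathcal E:=\frac{2\omega'}{\omega}|a-b||g|+\frac{|g|^2}{L\omega}+400(N+1)\leq\frac{C}{\rho},
\]
for a constant $C=C(N)$. We multiply by $\rho^2/(L\omega)$ and use \eqref{eq:theta} to find that
\begin{align*}
\frac{C\rho}{L\omega}&\geq-\theta^2|a-b|^2+(\theta-\theta^2)|a+b|^2-2\theta\,a\cdot b\\
&=\theta(1-2\theta)\big(|a|^2+|b|^2\big).
\end{align*}
Because $\rho\leq 1$, we have $\theta\geq 1/4$, while $1-2\theta=\rho^{1/4}/2$. Together with \eqref{eq:abBounds}, this gives
\[
\frac{\rho^{1/4}}{16}\leq\frac{Ce^2\rho^{1/2}}{L}.
\]
Since $0<\rho\leq 1$, this is impossible when $L>16Ce^2$.
\end{step}
The contradiction establishes \eqref{eq:Claim} and hence the proposition.
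\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Product}]
We may assume that $\sup_{E_i(1)}u_i=1$ for $i=1,2$. Since $\Lambda=1$, the functions $U_1$ and $U_2$ in Lemma \ref{lem:Lifting} satisfy the hypotheses of Proposition \ref{prop:TwoPoint}. If $r\leq 1/2$ and $X,Y\in\BB_r$, then $\rho(X,Y)\leq 2r$ by \eqref{eq:rhoBounds}. As $T_i\BB_r=E_i(r)$, we obtain \eqref{eq:Product} for $r\leq 1/2$. For $r>1/2$, the inequality holds with any $K\geq 2$.
\end{proof}

\section{The monotonicity formula}
\label{sec:Monotonicity}
Proposition \ref{prop:TwoPoint} yields a substitute for the Friedland--Hayman inequality on $S:=\partial\BB_1$. With that in hand, we can follow the argument of \cite{ACF} in $\RR^{N+1}$. For a non-zero function $\varphi\in H^1(S)$, define $\gamma(\varphi)\geq 0$ by
\[
\gamma(\varphi)\big(\gamma(\varphi)+N-1\big)\int_S\varphi^2=\int_S|\nabla_S\varphi|^2.
\]

\begin{lem}[Characteristic exponents for disjoint traces]
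\label{lem:FH}
Let $\varphi_1,\varphi_2\in H^1(S)\cap C(S)$ be non-negative and not identically zero. If $\varphi_1\varphi_2=0$ on $S\cap\{s=0\}$, then $\gamma(\varphi_1)+\gamma(\varphi_2)\geq 1$.
\end{lem}

\begin{proof}
For small $\eps>0$, choose open sets $\omega_i\subset S$, with smooth and possibly empty boundary, such that $\{\varphi_i\geq\eps\}\subset\omega_i$ and $\bar\omega_i\subset\{\varphi_i>0\}$. The characteristic exponent, $\gamma_i$, of $\omega_i$ is at most $\gamma((\varphi_i-\eps)_+)$. The corresponding functions \eqref{eq:Homogeneous} have disjoint traces. Proposition \ref{prop:TwoPoint} therefore gives $r^{\gamma_1+\gamma_2}\leq Cr$ for $0<r\leq 1/2$, and so $\gamma_1+\gamma_2\geq 1$. We conclude by letting $\eps\to 0$, since $(\varphi_i-\eps)_+\to\varphi_i$ in $H^1(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Monotonicity}]
Let $U_i$ be as in Lemma \ref{lem:Lifting}. These functions are continuous, non-negative, and subharmonic, so they belong to $H^1_{\mathrm{loc}}(\BB_1)$. Set
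\[
I_i(r):=\int_{\BB_r}|DU_i|^2|X|^{1-N}\,dX.
\]
We have $|DU_i|^2=\langle A_iDu_i,Du_i\rangle\circ T_i$. Integrating first along the lines parallel to $\ker T_i$, we find that
\[
I_i(r)=(\det A_i)^{-1/2}\int_{E_i(r)}\langle A_iDu_i,Du_i\rangle\,k_r(|x|_i)\,dx.
\]
Thus, $\Phi(r)$ is a constant multiple of $r^{-2}I_1(r)I_2(r)$.

For a smooth, non-negative, subharmonic function $U$, we have $2|DU|^2\leq\Delta(U^2)$. We multiply this inequality by $|X|^{1-N}$, apply Green's formula, and discard the non-positive contribution from the origin. By mollification, we obtain
\begin{equation}
\label{eq:Green}
I_i(r)\leq r^{1-N}\int_{\partial\BB_r}\left(U_i\,\partial_rU_i+\frac{N-1}{2r}U_i^2\right),\qquad\hbox{for a.e. }r\in(0,1).
\end{equation}
In particular, $I_i$ is finite and locally absolutely continuous on $(0,1)$.

Suppose that $I_1(r)I_2(r)>0$. By the maximum principle, neither of the functions $\varphi_i:=U_i(r\,\cdot)|_S$ vanishes identically. For almost every such $r$, they belong to $H^1(S)$ and, with $\gamma_i:=\gamma(\varphi_i)$,
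\begin{align*}
I_i'(r)&=r^{1-N}\int_{\partial\BB_r}\left((\partial_rU_i)^2+\frac{\gamma_i^2+(N-1)\gamma_i}{r^2}U_i^2\right)\\
&\geq\frac{2\gamma_i}{r}\,r^{1-N}\int_{\partial\BB_r}\left(U_i\,\partial_rU_i+\frac{N-1}{2r}U_i^2\right)\geq\frac{2\gamma_i}{r}I_i(r),
\end{align*}
where we used \eqref{eq:Green}. Lemma \ref{lem:FH} now gives $\Phi'/\Phi\geq 2(\gamma_1+\gamma_2-1)/r\geq 0$ almost everywhere on the interval where $\Phi>0$. Since $\Phi$ vanishes to the left of that interval, it is non-decreasing on $(0,1)$.
\end{proof}

\section{Optimality of the exponent}
\label{sec:Optimality}
We construct two families of homogeneous admissible pairs and prove the lower bound in \eqref{eq:TwoSided}. These three results give Theorem \ref{thm:Exponent}.

\subsection{Extremal pairs in dimension three}
The two cones in the following example are complementary. Nevertheless, each of them is close to the complement of a half-plane in the metric defined by its own operator.

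\begin{prop}[Pairs with degree close to $1/2$]
\label{prop:Example}
Let $N=3$ and, for $0<\delta<1$, let
\[
A_1:=\diag(1,\delta^2,1)\qquad\hbox{and}\qquad A_2:=\diag(\delta^2,1,1).
\]
There is a pair, $(u_1,u_2)$, which satisfies the hypotheses of Theorem \ref{thm:Holder} and consists of non-zero homogeneous functions of one degree, $\alpha_\delta>0$. Moreover, $\alpha_\delta\to 1/2$ as $\delta\to 0$.
\end{prop}

\begin{proof}
Let $f(x):=x_2^2-x_1^2-\delta x_3|x|$, and set $\Gamma_1:=\{f<0\}$ and $\Gamma_2:=\{f>0\}$. The involution $R(x):=(x_2,x_1,-x_3)$ exchanges $\Gamma_1$ with $\Gamma_2$ and $L_1$ with $L_2$.

The critical values of $f$ on the unit sphere are $\pm\delta$ and $\pm(1+\delta^2/4)$. Hence, the common boundary, $\Sigma$, of the two cones is smooth away from the origin. The cone $\Gamma_1$ is connected. Indeed, rotating a point of $\Gamma_1$ about the $x_3$-axis toward the plane $\{x_2=0\}$ decreases $f$, and $\Gamma_1$ meets the unit circle of that plane in a single arc.

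In the coordinates $y=(x_1,x_2/\delta,x_3)$, the operator $L_1$ is the Laplacian. The cone $\Gamma_1$ meets the sphere $\{|y|=1\}$ in the smooth, connected domain
\[
\omega_\delta=\big\{|y|=1:\ \delta^2y_2^2<y_1^2+\delta y_3|x|\big\},\qquad\hbox{where }|y_3|\leq|x|\leq 1.
\]
Let $\alpha_\delta>0$ be its characteristic exponent, let $u_1$ be the corresponding function \eqref{eq:Homogeneous} of $y$, and let $u_2:=u_1\circ R$. This pair is admissible, and $L_iu_i=0$ on $\Gamma_i$. The measure $\mu_i$ is carried by $\Sigma$. It has no atom at the origin, because $\mu_i(B_r)\leq Cr^{1+\alpha_\delta}$ by homogeneity. Its density on $\Sigma\setminus\{0\}$ is the inward conormal derivative of $u_i$, which is continuous, homogeneous of degree $\alpha_\delta-1$, and positive by the Hopf lemma. This proves \eqref{eq:Flux}, for some $\kappa=\kappa(\delta)$.

Theorem \ref{thm:Product} implies that $\alpha_\delta\geq 1/2$. For the opposite inequality, let $\varphi$ be the restriction of $\Real\sqrt{y_3+iy_1}$ to $\{|y|=1\}$. It vanishes exactly on $\{y_1=0,\ y_3\leq 0\}$, and elsewhere it is a positive eigenfunction with eigenvalue $3/4$. Fix a small $\eps>0$. On the compact set $\{\varphi\geq\eps\}$, we have $\max\{|y_1|,y_3\}\geq c$, for some $c=c(\eps)>0$. Consequently,
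\[
y_1^2+\delta y_3|x|\geq\min\{c^2-\delta,\ \delta c^2\}>\delta^2
\]
on that set when $\delta$ is small, and so $\{\varphi\geq\eps\}\subset\omega_\delta$. Using $(\varphi-\eps)_+$ as a test function and integrating by parts, we obtain
\[
\limsup_{\delta\to0}\alpha_\delta(\alpha_\delta+1)\leq\frac34\cdot\frac{\int\varphi(\varphi-\eps)_+}{\int(\varphi-\eps)_+^2}.
\]
The right-hand side tends to $3/4$ as $\eps\to 0$. Hence, $\alpha_\delta\to 1/2$.
\end{proof}

\begin{rmk}[Extension to higher dimensions]
\label{rmk:Cylinder}
When $N>3$, we regard $u_1$ and $u_2$ as functions on $\RR^N$ and complete $A_1$ and $A_2$ by an identity block. Then $\Lambda=1$ and the conclusions of Proposition \ref{prop:Example} still hold. For these pairs, $\Phi(r)$ is a positive multiple of $r^{4\alpha_\delta-2}$. Thus, the factor $r^{-2}$ in \eqref{eq:Phi} cannot be replaced by $r^{-2-\eps}$ for any $\eps>0$.
\end{rmk}

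\subsection{Dependence on $\Lambda$ in higher dimensions}
We treat the two inequalities in \eqref{eq:TwoSided} in turn.

\begin{prop}[Upper bound]
\label{prop:Upper}
If $\Lambda>1$, then $\nu(A_1,A_2)\leq 16/\log\Lambda$.
\end{prop}

\begin{proof}
Necessarily $N\geq 4$, and we may assume that $A_1=I$ and $A_2=\diag(\lambda_1,\ldots,\lambda_N)$. Let $\tau:=\Lambda^{-1/4}$. On the unit sphere in $\RR^2\times\RR^2$, consider the domain $\omega:=\{|y'|>\tau|y''|\}$. Write $\tan\phi=|y'|/|y''|$, so that the surface measure is $4\pi^2\sin\phi\cos\phi\,d\phi$ on functions of $\phi$. The test function
\[
\eta:=\min\left\{1,\ \frac{(\log(\tau^{-1}\tan\phi))_+}{\log\tau^{-1}}\right\}
\]
has Dirichlet energy $4\pi^2/\log\tau^{-1}$, and $\int\eta^2\geq\pi^2$. The characteristic exponent of $\omega$ therefore obeys $\gamma(\gamma+2)\leq 16/\log\Lambda$, and so $\gamma\leq 8/\log\Lambda$.

Let $W$ be the corresponding function \eqref{eq:Homogeneous} on $\RR^4$. Write $x':=(x_1,x_2)$ and $x'':=(x_{N-1},x_N)$, and set
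\[
u_1(x):=W(x',x''),\qquad u_2(x):=W\left(\frac{x_{N-1}}{\sqrt{\lambda_{N-1}}},\frac{x_N}{\sqrt{\lambda_N}},\frac{x_1}{\sqrt{\lambda_1}},\frac{x_2}{\sqrt{\lambda_2}}\right).
\]
Then $L_iu_i\geq 0$. If $u_1(x)>0$, then $|x'|>\tau|x''|$. If $u_2(x)>0$, then $\Lambda^{-1/2}|x''|>\tau|x'|$, that is, $|x'|<\tau|x''|$. The pair is therefore admissible, and the conclusion follows from \eqref{eq:UpperBound}.
\end{proof}

\begin{prop}[Lower bound]
\label{prop:Lower}
There is a positive constant, $c=c(N)$, such that $\nu(A_1,A_2)\geq c\Lambda^{-N/2}$.
\end{prop}

\begin{proof}
Let $W:\BB_1\to[0,1]$ be continuous and subharmonic. Suppose that $W(\cdot,0)$ vanishes on a compact set $Z\subset\bar B_{1/2}$, with Lebesgue measure $|Z|$. We claim that
\begin{equation}
\label{eq:Decay}
W\leq 1-c|Z|\qquad\hbox{on }\BB_{1/2}.
\end{equation}
Let $\mathcal G$ be the positive Green's function of $\BB_1$, and set $\psi(X):=\int_Z\mathcal G(X,(y,0))\,dy$. The function $\psi$ is continuous on $\bar\BB_1$, harmonic off $Z\times\{0\}$, and zero on $\partial\BB_1$. Since $\mathcal G(X,Y)\leq C|X-Y|^{1-N}$, it is bounded by a constant, $C_1=C_1(N)$. The maximum principle gives $W+\psi/C_1\leq 1$. As $\psi\geq c|Z|$ on $\BB_{1/2}$, we obtain \eqref{eq:Decay}.

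Now let $U_1$ and $U_2$ be as in Lemma \ref{lem:Lifting}, and set $\Pi(r):=\sup_{\BB_r}U_1\,\sup_{\BB_r}U_2$ for $0<r\leq 1$. By \eqref{eq:Traces}, one of the functions $U_1(M\,\cdot,0)$ and $U_2(\cdot,0)$ vanishes on at least half of the closed ball of radius $r/(2\sqrt\Lambda)$. The matrix $M$ maps this ball into $\bar B_{r/2}$, and $\det M\geq 1$. Hence, one of the traces $U_i(\cdot,0)$ vanishes on a compact subset of $\bar B_{r/2}$ with measure at least $c\Lambda^{-N/2}r^N$. After rescaling, \eqref{eq:Decay} yields
\[
\Pi(r/2)\leq\big(1-c\Lambda^{-N/2}\big)\Pi(r).
\]
Iterating this inequality gives the result, since $\Pi(r)=\sup_{E_1(r)}u_1\,\sup_{E_2(r)}u_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Exponent}]
When $\Lambda=1$, Theorem \ref{thm:Product} gives $\nu\geq 1$. Proposition \ref{prop:Example}, Remark \ref{rmk:Cylinder}, and \eqref{eq:UpperBound} show that the infimum over such pairs is $1$. Propositions \ref{prop:Upper} and \ref{prop:Lower} give \eqref{eq:TwoSided}. The final assertions follow because $\Lambda=1$ when $N=3$, while $\Lambda$ takes arbitrarily large values when $N\geq 4$.
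\end{proof}

\section{Regularity of two-phase configurations}
\label{sec:Regularity}
The flux condition \eqref{eq:Flux} makes the two phases comparable in size near each free boundary point. The product estimate then bounds each phase separately.

\begin{proof}[Proof of Theorem \ref{thm:Holder}]
By homogeneity, we may assume that $0\leq u_1,u_2\leq 1$. Constants in this proof depend on $A_1$, $A_2$, and $\kappa$. By symmetry, it is enough to estimate $u_1$.

Let $x_0\in B_{3/4}\cap\partial\{u_1>0\}$. Since $u_2=0$ on $\{u_1>0\}$, continuity gives $u_1(x_0)=u_2(x_0)=0$. Set
\[
m_i(r):=\sup_{B_r(x_0)}u_i\qquad\hbox{and}\qquad n_i(r):=\int_0^r\mu_i(B_\sigma(x_0))\,\sigma^{1-N}\,d\sigma.
\]
If $W\geq 0$ is continuous and subharmonic with $W(0)=0$, then Jensen's formula expresses its mean over $\partial B_r$ as a dimensional constant times $\int_0^r(\Delta W)(B_\sigma)\,\sigma^{1-N}d\sigma$. That mean is at most $\sup_{B_r}W$ and, by the Poisson formula, at least $c\sup_{B_{r/2}}W$. After a linear change of variables, we obtain constants $C_0\geq 1$ and $r_0>0$ such that
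\[
m_i(r)\leq C_0\,n_i(C_0r)\qquad\hbox{and}\qquad n_i(r)\leq C_0\,m_i(C_0r),\qquad 0<r\leq r_0.
\]
We decrease $r_0$ as needed below. By \eqref{eq:Flux}, we have $m_1(r)\leq\kappa C_0^2\,m_2(C_0^2r)$. Theorem \ref{thm:Product}, translated to $x_0$ and rescaled, now gives
\begin{equation}
\label{eq:Growth}
m_1(r)^2\leq\kappa C_0^2\,m_1(C_0^2r)\,m_2(C_0^2r)\leq Cr,\qquad 0<r\leq r_0.
\end{equation}

For $x\in\bar B_{1/2}$, let $d(x):=\min\{\dist(x,\{u_1=0\}),\,r_0/2\}$, and suppose that $d(x)>0$. Then $u_1\leq Cd(x)^{1/2}$ on $B_{d(x)}(x)$. This is trivial if $d(x)=r_0/2$, and otherwise it follows from \eqref{eq:Growth} at a nearest zero of $u_1$. Since $L_1u_1=0$ on that ball, the interior gradient estimate gives $|Du_1|\leq Cd(x)^{-1/2}$ on $B_{d(x)/2}(x)$.

Let $x,y\in\bar B_{1/2}$, with $d(y)\leq d(x)$. If $|x-y|<d(x)/2$, the gradient bound gives $|u_1(x)-u_1(y)|\leq C|x-y|^{1/2}$. Otherwise, both $u_1(x)$ and $u_1(y)$ are at most $Cd(x)^{1/2}\leq C|x-y|^{1/2}$. This proves the H\"older estimate.

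Given $\alpha>1/2$, we take the pair in Proposition \ref{prop:Example} and Remark \ref{rmk:Cylinder} with $\delta$ so small that $\alpha_\delta<\alpha$. Neither function is $C^{0,\alpha}$ at the origin.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Bellman}]
The normalization \eqref{eq:Normalization} only multiplies $\mu_2$ by a constant. It therefore suffices to produce an admissible pair with $L_iu_i=0$ on $\{u_i>0\}$ and $L_1u_1=L_2u_2$. We apply Theorem \ref{thm:Holder} on balls compactly contained in $B_1$.

In the first case, $u$ is continuous by the theorem of De Giorgi and Nash \cite[Chapter 8]{GilbargTrudinger}. Let $u_1:=u_+$ and $u_2:=(-u)_+$. Then $A(u)Du=A_1Du_1-A_2Du_2$ almost everywhere, and so $L_1u_1=L_2u_2$. Each $u_i$ solves $L_iu_i=0$ where it is positive and is therefore a subsolution. Theorem \ref{thm:Holder} gives the conclusion.

In the second case, the operator is concave and uniformly elliptic, so $v\in C^2(B_1)$ by the Evans--Krylov theorem \cite[Chapter 6]{CaffarelliCabre}. Let $u_1:=L_2v$ and $u_2:=L_1v$. These functions are continuous and non-negative, and their product is zero. On $\{u_1>0\}$, we have $L_1v=0$ and hence $L_1u_1=0$. Similarly, $L_2u_2=0$ on $\{u_2>0\}$. Operators with constant coefficients commute, so $L_1u_1=L_2u_2$ in the sense of distributions. Theorem \ref{thm:Holder} shows that $L_1v=u_2$ belongs to $C^{0,1/2}_{\mathrm{loc}}(B_1)$. Interior Schauder theory \cite[Chapter 6]{GilbargTrudinger} then gives $v\in C^{2,1/2}_{\mathrm{loc}}(B_1)$.
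\end{proof}

\end{document}
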